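\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage[british]{babel}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bz}{\mathbf{z}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{setup}[equation]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Uniform effectivity for integral points on curves]{Effectivity for integral points on curves, uniformly in the curve and in the field}
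\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the height of the integral points on an affine curve of any genus with at least three rational points at infinity. The bound is effective, is linear in the height of the curve, and extends to points with a denominator. A single constant serves for all extensions of the ground field, whatever their degree and discriminant, in which the places of $S$ do not split too much, and our condition on the splitting is sharp. Through an \'etale cover we also treat every curve of positive genus with one point removed. This includes all fibres of the genus 2 families in which Corvaja, Lombardo and Zannier treated a dense set. The proof uses the Riemann--Roch theorem, the box principle and one determinant.
\end{abstract}

\maketitle

\section{Introduction}

Siegel proved that an affine curve over a number field has only finitely many integral points if it has positive genus or at least three points at infinity. His proof does not bound these points. Baker's estimates for linear forms in logarithms give bounds in genus $0$ and $1$, and for some special curves of higher genus. The most satisfactory result of this kind concerns the Thue equation $F(x,y)=m$. By a theorem of Feldman \cite{Fe}, for fixed $F$ the solutions are bounded by a power of $2|m|$, so their logarithmic height is \emph{linear} in that of the equation. For curves of genus $1$, the bounds of Baker--Coates \cite{BaCo} and Schmidt \cite{Schm} for this height are already exponential.

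A test case in higher genus, put forward in \cite{CLZ}, is the family
\begin{equation}\label{E.quartic}
y^4+ay^2+xy+x^3+bx^2=0,
\end{equation}
whose general member has genus $2$ and one point at infinity.

\subsection{Background and goals}

Corvaja, Lombardo and Zannier \cite{CLZ} consider a family $X_t$ of curves of genus $2$ with one point removed, whose moduli map to $M_2$ is dominant and generically finite. Their main theorem provides a complex-analytically dense set of algebraic $t$ for which the integral points of $X_t$ are computable over every number field. They pass to an \'etale cover with three points at infinity. They then choose $t$ so that the differences of these points are torsion in the Jacobian, which produces the two units required by a criterion of Bilu \cite{Bi}. Landesman and Poonen \cite{LP} give evidence that for most curves no cover carries such units.

We shall see that the torsion condition is unnecessary. We also obtain, in every genus, a bound of the same quality as Feldman's, and we free this bound as far as possible from the field over which the curve and the point are defined.

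\medskip

{\bf Some terminology}. For a place $w$ of a number field $L$, let $|\cdot|_w$ extend the usual real or $p$-adic absolute value, and put $\mu_w=[L_w:\Q_w]/[L:\Q]$. For a vector $P$ over $L$, let $|P|_w$ be the largest absolute value of a coordinate. Given a finite set $\Sigma$ of places of $L$, we write
\[
h(P)=\sum_w\mu_w\log^+|P|_w,\qquad h^\Sigma(P)=\sum_{w\notin\Sigma}\mu_w\log^+|P|_w .
\]
If $\Sigma$ contains the infinite places, then $h^\Sigma(P)$ measures the denominator of $P$ outside $\Sigma$, and it vanishes exactly when $P$ is $\Sigma$-integral. However, our sets of places need not contain the infinite ones. For a number field $K$ and a finite set $S$ of its places, $D_K$ is the absolute value of the discriminant and $N_S$ is the product of the norms of the finite places in $S$.

A \emph{curve of complexity at most $\delta$ over $L$} is a geometrically irreducible curve $X$, in an affine space of dimension at most $\delta$, given as the zero set of at most $\delta$ polynomials over $L$ of degree at most $\delta$. It may be singular. We let $h(X)$ be the height of the vector of all coefficients of these polynomials. We write $\tilde X$ for the smooth projective model. The genus of $X$ is that of $\tilde X$, and the \emph{points at infinity} are the poles of the coordinates on $\tilde X$.

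\medskip

{\bf Our results}. The main one is the following.

\begin{theorem}\label{T}
Let $K$ be a number field of degree at most $d$ and let $S$ be a finite set of places of $K$. Let $L$ be any finite extension of $K$, and let $X$ be a curve of complexity at most $\delta$ over $L$ having $n\ge3$ distinct $L$-rational points at infinity. Let $\Sigma$ be a set of places of $L$ which contains all places above $S$ and satisfies
\begin{equation}\label{E.range}
\#\Sigma\le\#S+n-3 .
\end{equation}
Then every $P\in X(L)$ satisfies
\[
h(P)\le (3D_KN_S)^{c}\,\bigl(1+h(X)+h^\Sigma(P)\bigr),
\]
where $c$ is effectively computable in terms of $d$ and $\delta$ alone.
\end{theorem}

\begin{remark}\phantom{}
\begin{enumerate}
\item Condition \eqref{E.range} always holds for $L=K$ and $\Sigma=S$. So the $S$-integral points of $X$ have height at most a constant times $1+h(X)$. Nothing is assumed about the Jacobian, and $X$ may have further points at infinity.
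\item The constant depends neither on the degree nor on the discriminant of $L$. If $S$ contains the infinite places, \eqref{E.range} says that $\OO_{L,\Sigma}^*/\OO_{K,S}^*$ has rank at most $n-3$. This limits the degree of $L$ but not its discriminant. If $S$ consists of finite places, it limits neither.
\item Runge's method \cite{Bo83} is also uniform in $L$, but it requires $\#\Sigma\le n-1$. In \eqref{E.range} the set $S$ may be arbitrarily large.
\item The linear dependence on $h(X)$ is best possible. Moreover, for every $n\geq 3$ the theorem becomes false if $n-3$ is replaced by $n-2$ in \eqref{E.range}. See \S\ref{SS.sharp}.
\end{enumerate}
\end{remark}

For curves with fewer points at infinity we use an \'etale cover, at the price of a factor involving the primes of bad reduction.

\begin{theorem}\label{T.one}
Let $X$ be a curve of positive genus and complexity at most $\delta$ over a number field $K$ of degree at most $d$, with a $K$-rational point at infinity. Let $\mathfrak f$ be the product of the norms of the primes at which the Jacobian of $\tilde X$ has bad reduction. For every finite set $S$ of places of $K$ and every $P\in X(K)$,
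\[
h(P)\le (3D_KN_S\mathfrak f)^{c}\,\bigl(1+h(X)+h^S(P)\bigr),
\]
with an effectively computable $c=c(d,\delta)$.
\end{theorem}

\begin{corollary}\label{C.all}
Let $X$ be a curve of complexity at most $\delta$ over a number field $K$ of degree at most $d$, of positive genus or with at least three points at infinity. Its $S$-integral points satisfy $h(P)\le(3D_KN_S\exp h(X))^{c}$, with an effectively computable $c=c(d,\delta)$.
\end{corollary}

Thus in the theorem of \cite{CLZ} the dense set can be replaced by the set of all algebraic parameters. No hypothesis on the moduli map or on the removed point is needed, and the bound is uniform in the parameter. The following two improvements are out of our reach.

\begin{question}
Can the present method remove the factor $\mathfrak f$ from Theorem \ref{T.one}? Can it remove the term $h^S(P)$ when the genus is at least $2$?
\end{question}

We now describe the closest related work. Harrison \cite{Ha} and Mello \cite{Me} bound integral points on curves in terms of generators of the Mordell--Weil group of the Jacobian; see \cite{Me} for earlier results of Hirata-Kohno and Bosser--Surroca. Mello's bound is linear in the integrality defect, the analogue of our $h^S(P)$. Following Levin \cite{Le}, he also combines linear forms in logarithms with Runge's method, and so treats quadratic points on non-hyperelliptic curves when $n>\#S$. For quadratic points Theorem \ref{T} asks for $n\geq\#S+3$, but it needs no Mordell--Weil generators.

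Two far-reaching results have recently been announced. We know them only through the accounts in \cite{As} and \cite{Me}, and we do not use them. The first, by Alp\"oge and an anonymous collaborator, is an effective Mordell theorem with a bound linear in the height of the curve, for which a formal verification is reported. The second, in a preprint of OpenAI, is an effective form of Vojta's conjecture for points of bounded degree. If they are correct, they should supersede those of our statements which concern one fixed number field. Their bounds, however, depend on the degree and discriminant of the field of the point, and Theorem \ref{T} involves neither. For a fixed curve, part of Theorem \ref{T} could probably be recovered from them with further work. We see no way to do so when the curve varies over fields of unbounded degree.

Our proof borrows several ideas. Producing a number close to $1$ by the box principle, to play the part of the missing first solution in the Thue--Siegel method, is the approach of Bombieri \cite{Bo93} and Bombieri--Cohen \cite{BoCo} to $\G_m$. Our determinant is an interpolation determinant in the sense of Laurent \cite{La}, modelled on Mahler's approximations to binomial functions \cite{Ma}. Its non-vanishing is a difference version of the classical Wronskian argument. Riemann--Roch spaces supported at three or more points at infinity are the basis of the ineffective proof of Siegel's theorem by Corvaja and Zannier \cite{CZ}.

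\subsection{Some explicit examples}

The two statements below are proved in \S\ref{S.examples}. The first extends Feldman's theorem, which is the case of constant $G$. Finiteness for these equations follows from Siegel's theorem; see Schinzel \cite{Schi}.

\begin{corollary}\label{C.FG}
Let $F\in\Z[x,y]$ be a form of degree $m\ge3$, irreducible over $\Q$. There is an effectively computable $C=C(F)$ with the following property. If $G\in\Z[x,y]$ has degree less than $m$ and coefficients of absolute value at most $B\geq 2$, then all integer solutions of $F(x,y)=G(x,y)$ satisfy $\max(|x|,|y|)\le B^{C}$.
\end{corollary}

The second uses the uniformity in the degree. Let $\Omega$ be the maximal real subfield of the field generated by all roots of unity of $p$-power order, where $p$ is a fixed prime.

\begin{corollary}\label{C.tower}
Let $F\in\Z[x,y]$ be a positive definite form of degree $m\ge4$ without multiple factors, and let $S_0$ be a finite set of primes. There is an effectively computable $C=C(F,p,S_0)$ with the following property. Let $G\in\Omega[x,y]$ have degree less than $m$, with $F-G$ absolutely irreducible. Then every solution of $F(x,y)=G(x,y)$ in $\Omega^2$ which is integral at all primes outside $S_0$ satisfies $h(x,y)\le C(1+h(G))$. Here $h(G)$ is the height of the vector of coefficients of $G$.
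\end{corollary}

\section{Curves with marked points at infinity and their auxiliary functions}\label{S.functions}

Throughout the paper, $c$ denotes positive effectively computable numbers which depend only on $d$ and $\delta$ and may change from one occurrence to the next. In this section they depend only on $\delta$. They never depend on $L$.

\subsection{Parameter spaces}\label{SS.param}

The coefficient vectors of the systems of equations allowed in complexity at most $\delta$ fill finitely many affine spaces over $\Q$. Those which define a geometrically irreducible curve form a constructible set. We partition this set into finitely many integral affine $\Q$-varieties $\TT$, each of which carries:
\begin{itemize}
\item a smooth projective family $\tilde{\mathcal X}\to\TT$ with geometrically connected fibres;
\item a divisor $Z\subset\tilde{\mathcal X}$ which is finite and \'etale over $\TT$;
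\item a finite morphism from $\tilde{\mathcal X}\setminus Z$ to affine space over $\TT$, which on each fibre is the normalisation of the corresponding curve.
\end{itemize}
This is possible by noetherian induction. Indeed, the objects exist at the generic point of any integral subvariety, since the characteristic is $0$. They extend to a dense open set, and one repeats the argument on the complement. We call this procedure \emph{spreading out}. In each of our uses it involves only standard algorithms (elimination, normalisation, computation of Riemann--Roch spaces), so it is effective. In particular, the genus and the number of points at infinity are at most $c$.

The ordered $n$-tuples of distinct points in the fibres of $Z$ form a finite \'etale $\TT$-scheme $\TT_n$. A curve $X/L$ with $n$ distinct $L$-rational points at infinity defines a point $t\in\TT_n(L)$. If $\rho$ is a fixed regular function on a fixed locally closed subvariety $\TT'\subset\TT_n$ and $t\in\TT'$, then
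\begin{equation}\label{E.param}
h(\rho(t))\le c\,(1+h(X)).
\end{equation}
Indeed, regular functions on $\TT$ are locally quotients of polynomials in the coefficients. Regular functions on $\TT_n$ are integral over those on $\TT$, and regular functions on $\TT'$ are locally quotients of those on $\TT_n$.

\begin{setup}\label{setup}
Let $X/L$ have complexity at most $\delta$ and genus $g$, and let $q_1,\dots,q_n\in\tilde X(L)$ be distinct points at infinity. Put $e=2g+1$. For $\mm\in\Z^n$, let $\LL(\mm)$ be the Riemann--Roch space over $L$ of the divisor $e\sum_i(m_i+1)q_i$. By the Riemann--Roch theorem we can choose:
\begin{enumerate}
\item functions $f_i$ with polar divisor $eq_i$, for $1\le i\le n$;
\item functions $\phi_{i,j}$ with polar divisor $(e+j)q_i$, for $1\le i\le n$ and $1\le j\le e$;
\item a basis $\BB_0$ of $\LL(\mathbf 0)$.
\end{enumerate}
Let $\Phi=\BB_0\cup\{\phi_{i,j}\}$ and $\BB=\BB_0\cup\{f_i^b\phi_{i,j}:b\ge0\}$. The functions $f_i^b\phi_{i,j}$ realise each pole order greater than $e$ at $q_i$ exactly once. Hence $\BB$ is a basis of the ring of functions with no poles outside the $q_i$. If all $m_i\ge0$, then $\BB_0$ and the $f_i^b\phi_{i,j}$ with $b<m_i$ form a basis of $\LL(\mm)$.

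For $u$ in this ring, $\|u\|_w$ denotes the maximum (for finite $w$) or the sum (for infinite $w$) of the absolute values of the coordinates of $u$ in $\BB$.

A smooth point $P\in X(L)$ is regarded as a point of $\tilde X(L)$. We attach to it the numbers
\[
\lambda_{i,w}=\log^+|f_i(P)|_w,\qquad\lambda_w=\max_i\lambda_{i,w},\qquad H=\sum_w\mu_w\lambda_w .
\]
\end{setup}

\begin{lemma}\label{L.uniform}
The singular points of $X$ have height at most $c(1+h(X))$. Moreover, the choices in Setup \ref{setup} can be made so that the following holds. There are real numbers $A_w\ge1$, almost all equal to $1$, with $A_w\ge2$ for infinite $w$ and
\[
\sum_w\mu_w\log A_w\le c\,(1+h(X)),
\]
such that for all $w$, all $\phi\in\Phi$ and all smooth $P\in X(L)$:
\begin{enumerate}
\item[(a)] $\|f_i\phi\|_w\le A_w$ for all $i$;
\item[(b)] $\log|\phi(P)|_w\le\log A_w+2\lambda_w$;
\item[(c)] if $\lambda_{i,w}=\lambda_w$, then $\lambda_{j,w}\le\log A_w$ for all $j\ne i$;
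\item[(d)] $\lambda_w\le\log A_w+c\log^+|P|_w$;
\item[(e)] $h(P)\le c\,(1+h(X)+H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We spread out from the generic point of an integral subvariety $\TT'$ of $\TT_n$, with function field $\mathsf k$. Make the choices of Setup \ref{setup} over $\mathsf k$. The function $f=f_1+\dots+f_n$ has polar divisor $E=e\sum q_i$. We record finitely many identities with coefficients in $\mathsf k$.
\begin{enumerate}
\item[(i)] The expansions of the products $f_i\phi$ in the basis $\BB$.
\item[(ii)] If the poles of $u$ are bounded by $aE$, its characteristic polynomial over $\mathsf k(f)$ gives a relation $u^{en}+p_1(f)u^{en-1}+\dots+p_{en}(f)=0$, where $p_l$ is a polynomial of degree at most $al$. We record this for $u\in\Phi$ with $a=2$, and for $u=f_if_j$, $i\neq j$, with $a=1$.
\item[(iii)] For each $f_i$, an equation of integral dependence over the coordinate ring of the curve.
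\item[(iv)] For each coordinate $y$, a relation $\sum_lp_l(f)y^l=0$ in which the polynomials $p_l$ have no common factor, together with a polynomial identity $\sum_lp_lp_l^*=1$.
\item[(v)] For each coordinate $y$, a monic polynomial in $y$ which vanishes at the singular points.
\end{enumerate}
Shrink $\TT'$ so that all coefficients in these identities are regular, the chosen functions specialise to admissible choices on every fibre, and (i)--(v) hold on every fibre. Let $\rho$ be the vector of all these coefficients. If $X$ corresponds to $t\in\TT'(L)$, put $A_w=\max(1,|\rho(t)|_w)$ for finite $w$, and multiply this by a large constant for infinite $w$. The bound for $\sum\mu_w\log A_w$ follows from \eqref{E.param}.

Now (a) follows from (i). A root of a monic polynomial $Y^r+a_1Y^{r-1}+\dots+a_r$ has absolute value at most $2\max_l|a_l|_w^{1/l}$, and the factor $2$ can be omitted for finite $w$. Hence (iii) gives (d), while (ii) gives (b) and also
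\[
\log|f_i(P)f_j(P)|_w\le\log A_w+\lambda_w\qquad(i\ne j).
\]
This last inequality implies (c) if $\lambda_w>0$, and (c) is trivial if $\lambda_w=0$. By (iv), each coordinate of $P$ is a root of a non-zero polynomial whose coefficient vector has height at most $c(1+h(X)+H)$, which gives (e). Finally, (v) bounds the singular points.
\end{proof}

\subsection{Functions with prescribed zeros and poles}

From now on the choices are made as in Lemma \ref{L.uniform}.

\begin{lemma}\label{L.mult}
Let $M\ge1$ be an integer, let $u\in\LL(M,\dots,M)$, and let $\Pi$ be a monomial in $f_1,\dots,f_n$ of degree at most $nM$. Then $\|\Pi u\|_w\le A_w^{cM^2}\|u\|_w$.
\end{lemma}

\begin{proof}
Let $V_i$ be the span of $\BB_0$ and of the $f_i^b\phi_{i,j}$ with $i$ fixed. It consists of the functions in the span of $\BB$ whose poles away from $q_i$ have order at most $e$. Multiplication by $f_i$ preserves $V_i$, and by (a) its operator norm on $V_i$ is at most $A_w$. For every $l$ we have $f_l\phi_{i,j}\in V_i$, so
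\[
\|f_l\cdot f_i^b\phi_{i,j}\|_w=\|f_i^b\cdot f_l\phi_{i,j}\|_w\le A_w^{b+1}.
\]
Thus, for $R\geq1$, multiplication by $f_l$ maps $\LL(R,\dots,R)$ to $\LL(R+1,\dots,R+1)$ with norm at most $A_w^R$. We apply this at most $nM$ times, always with $R\le(n+1)M$.
\end{proof}

The next proposition provides our substitute for the powers of a unit. The essential point is that the term $2\lambda_w$ in \eqref{E.size} does not grow with $\mm$.

\begin{proposition}\label{P.functions}
There is an effectively computable $c_1=c_1(\delta)$ with the following property. Let $P\in X(L)$ be smooth, let $M\geq1$ be an integer, and put $B_w=c_1M^3\log A_w$. For each $\mm\in\Z^n$ with $\max|m_i|\le M$ and $\sum m_i>-n$ there is $\sigma\in L^*$ such that
\begin{equation}\label{E.size}
\log|\sigma|_w\le B_w+2\lambda_w+\sum_im_i\lambda_{i,w}\qquad\text{for all }w.
\end{equation}
Suppose moreover that $m_1=0$ and $f_1(P)\ne0$. Let $1\le r\le M$ be an integer, and put
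\[
\bz=\bigl(f_1(P)^{b-r}\phi_{1,j}(P)\bigr)_{0\le b<r,\ 1\le j\le e}\in L^{er}.
\]
Then there is $\ba\in L^{er}$, with $\log|\ba|_w\le B_w$ for all $w$, such that
\begin{equation}\label{E.approx}
\log|\sigma|_w\le B_w+2\lambda_w,\qquad\log|\sigma-\ba\cdot\bz|_w\le B_w-(r-2)\lambda_w
\end{equation}
at every place $w$ with $\lambda_{1,w}=\lambda_w>0$.
\end{proposition}

\begin{proof}
Write $\mm=\mm^+-\mm^-$, where $m_i^\pm=\max(\pm m_i,0)$. The space $\LL(\mm^+)$ has dimension at most $cM$, and
\[
\LL(\mm)=\{u\in\LL(\mm^+): f_i^{m_i^-}u\in\LL(\mm^+)\text{ for all }i\}.
\]
By Lemma \ref{L.mult}, this is a linear system in the coordinates of $u$ whose coefficients are bounded by $A_w^{cM^2}$ at each $w$. By Cramer's rule $\LL(\mm)$ has a basis whose members satisfy
\[
\|u\|_w\le A_w^{cM^3}\qquad\text{for all }w.
\]
The factorials which occur at the infinite places are absorbed because $A_w\ge2$ there. The divisor $e\sum(m_i+1)q_i$ has degree at least $e>2g$, so it has no base point. Hence some member $u$ of this basis does not vanish at $P$. We put $\sigma=u(P)$.

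By (b) and the description of the basis of $\LL(\mm^+)$, every $u'\in\LL(\mm^+)$ satisfies
\begin{equation}\label{E.eval}
\log|u'(P)|_w\le\log\|u'\|_w+\log A_w+2\lambda_w+\sum_im_i^+\lambda_{i,w}.
\end{equation}
Given $w$, let $\Pi$ be the product of the $f_i^{m_i^-}$ over those $i$ with $|f_i(P)|_w>1$. Then $\Pi u\in\LL(\mm^+)$ and $\log|\Pi(P)|_w=\sum m_i^-\lambda_{i,w}$. So \eqref{E.size} follows from \eqref{E.eval} for $u'=\Pi u$ and Lemma \ref{L.mult}.

If $m_1=0$, the expansion of $f_1^ru$ in the basis $\BB$ has the form
\[
f_1^ru=\sum_{b<r}\sum_{j\le e}a_{b,j}f_1^b\phi_{1,j}+u^*,\qquad u^*\in\LL(\mm^+).
\]
Put $\ba=(a_{b,j})$. By Lemma \ref{L.mult}, both $|\ba|_w$ and $\|u^*\|_w$ are at most $A_w^{cM^3}$. Also
\[
\sigma-\ba\cdot\bz=u^*(P)/f_1(P)^r.
\]
If $\lambda_{1,w}=\lambda_w>0$, then $\log|f_1(P)|_w=\lambda_w$, and (c) gives $\sum m_i^+\lambda_{i,w}\le nM\log A_w$. So \eqref{E.approx} follows from \eqref{E.eval} for $u$ and for $u^*$.
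\end{proof}

\section{Two diophantine tools}\label{S.tools}

No curve appears in this section.

\subsection{A number close to $1$ in a prescribed direction}

Let $K$ be a number field of degree $d$, let $S$ be a set of $s$ places, and put $Q=3D_KN_S$. If $\omega$ rational primes lie below $S$, then $s\le d(\omega+1)$ and $N_S\ge(\omega+1)!$. Therefore
\begin{equation}\label{E.s}
(s+1)\log(s+2)\le c\log Q .
\end{equation}

\begin{lemma}\label{L.box}
Let $\ell_v$ be real numbers indexed by the places of $K$, vanishing outside $S$, with $\sum\mu_v\ell_v=0$ and $\sum\mu_v|\ell_v|=1$. Let $v_0\in S$ satisfy $\ell_{v_0}=0$, and let $\eta\ge1$. Then there are $\xi\in K\setminus\{0,1\}$ and a real number $\beta$ with $0<\beta\le(Q\exp\eta)^{c_2}$ such that
\[
\sum_v\mu_v\bigl|\log|\xi|_v-\beta\ell_v\bigr|\le1,\qquad\log|\xi-1|_{v_0}\le-\eta .
\]
Here $c_2$ is effectively computable in terms of $d$.
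\end{lemma}

\begin{proof}
We may add the infinite places to $S$, as this does not change $Q$. For an integer $j\ge0$, consider the fractional ideal defined by $\log|\alpha|_v\le2j\ell_v$ at all finite $v$. The logarithm of its norm is at most
\[
\log N_S-2jd\sum_{v\nmid\infty}\mu_v\ell_v=\log N_S+2jd\sum_{v\mid\infty}\mu_v\ell_v .
\]
Since $Q^d>D_K^{1/2}N_S$, Minkowski's theorem gives a non-zero $\alpha_j$ in this ideal such that $\log|\alpha_j|_v\le2j\ell_v+\log Q$ at all infinite $v$. Put $\varepsilon_{j,v}=\log|\alpha_j|_v-2j\ell_v$. The product formula gives $\sum\mu_v\varepsilon_{j,v}=0$, and the positive terms of this sum add up to at most $\log Q$. Hence
\[
\sum_v\mu_v|\varepsilon_{j,v}|\le2\log Q .
\]
We attach three pieces of data to $j$.
\begin{enumerate}
\item The prime-to-$S$ part of the ideal $(\alpha_j)$. It is an integral ideal of norm at most $Q^{2d}$. There are at most $\zeta_K(2)Y^2\le2^dY^2$ integral ideals of norm at most $Y$, so there are at most $Q^c$ possibilities.
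\item The integers $\lfloor s\mu_v\varepsilon_{j,v}\rfloor$ for $v\in S$. There are at most $(6s\log Q)^s$ possibilities. This is at most $Q^c$, by \eqref{E.s} and the inequality $(\log Q)^s\le s!\,Q$.
\item The position of $\alpha_j$ in $K_{v_0}$. Since $\ell_{v_0}=0$, we have $Q^{-2d}\le|\alpha_j|_{v_0}\le Q^{2d}$. The disc of radius $Q^{2d}$ in $K_{v_0}$ can be cut into at most $(Q\exp\eta)^c$ pieces of diameter at most $Q^{-2d}\exp(-\eta)$. (If $v_0$ is finite, its residue field has at most $Q$ elements.) We record the piece which contains $\alpha_j$.
\end{enumerate}
By the box principle, two integers $0\le j<j'\le(Q\exp\eta)^c$ have the same data. Put $\xi=\alpha_{j'}/\alpha_j$ and $\beta=2(j'-j)$. By (1) and (2), the number $\mu_v\bigl|\log|\xi|_v-\beta\ell_v\bigr|$ vanishes for $v\notin S$ and is at most $1/s$ for $v\in S$. This is the first inequality, and the second follows from (3). If $\xi$ were $1$, the first inequality would read $\beta\le1$, whereas $\beta\ge2$.
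\end{proof}

\subsection{A determinant}

Let $k,T\ge1$ be integers and put $N=6kT$. Let $\xi\in L\setminus\{0,1\}$. For each integer $0\le x<N$, let $\sigma_x\in L^*$ and $\ba_x=(a_{x,1},\dots,a_{x,k})\in L^k$ be given. We assume that
\begin{equation}\label{E.jumps}
(\sigma_x,\ba_x)\ne(\sigma_{x+1},\ba_{x+1})\quad\text{for fewer than $T$ values of $x$.}
\end{equation}

\begin{lemma}\label{L.zero}
Let $\psi_0,\dots,\psi_k$ be polynomials over $L$ of degree less than $2T$ such that
\[
\sigma_x\psi_0(x)\xi^x+\sum_{j=1}^ka_{x,j}\psi_j(x)=0\qquad(0\le x<N).
\]
Then $\psi_0=0$.
\end{lemma}

\begin{proof}
Suppose that $\psi_0\neq0$, and put $\varphi_0(x)=\psi_0(x)\xi^x$. Let $\varphi_1,\dots,\varphi_l$, where $0\le l\le k$, be a basis of the span of $\psi_1,\dots,\psi_k$ consisting of monic polynomials of distinct degrees $d_1,\dots,d_l$. We have
\[
\det\bigl(\varphi_i(x+b)\bigr)_{0\le b,i\le l}=\xi^xW(x),
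\]
where $W$ is a polynomial of degree less than $2T(l+1)\le4kT$.

We first show that $W\ne0$. By row operations we may replace $\varphi_i(x+b)$ by $\nabla^b\varphi_i(x)$, where $\nabla\varphi(x)=\varphi(x+1)-\varphi(x)$. Since $\xi\ne1$, each $\xi^{-x}\nabla^b\varphi_0$ is a polynomial of the same degree as $\psi_0$. For $i\ge1$ we have
\[
\nabla^b\varphi_i=d_i(d_i-1)\cdots(d_i-b+1)\,x^{d_i-b}+\text{lower terms}.
\]
Expand the determinant along the column $i=0$. The cofactor of row $b$ has degree at most $\sum d_i-\binom{l+1}2+b$. For $b=l$ this degree is attained, because the corresponding coefficient is, up to sign, the Vandermonde determinant of $d_1,\dots,d_l$. So the term $b=l$ has larger degree than all the others, and $W\ne0$.

On the other hand, suppose that $0\le x<N-l$ and that the pair $(\sigma,\ba)$ is the same at $x,x+1,\dots,x+l$. The assumed relation is then a linear dependence among the columns of our matrix, and it is non-trivial because $\sigma_x\ne0$. So $W(x)=0$. By \eqref{E.jumps} there are at least $N-l-l(T-1)\ge5kT$ such $x$. This exceeds the degree of $W$, a contradiction.
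\end{proof}

\begin{proposition}\label{P.det}
Assume \eqref{E.jumps}. Let $\bz\in L^k$, let $w_0$ be a place with $|\xi-1|_{w_0}\le1$, and put
\[
\varepsilon=\max_{0\le x<N}\max\bigl(|\xi-1|_{w_0}^T|\sigma_x|_{w_0},\ |\sigma_x-\ba_x\cdot\bz|_{w_0}\bigr).
\]
Let $h_1$ be the height of the vector $(\xi^x\sigma_x)_x$, and let $h_2$ be the height of the vector $(a_{x,j})_{x,j}$. Then
\[
\mu_{w_0}\log(1/\varepsilon)\le h_1+2kh_2+11kT\log(9k).
\]
\end{proposition}

\begin{proof}
Consider the following vectors of $L^N$, with entries indexed by $x$:
\[
U_{\tau,j}=\Bigl(\tbinom x\tau a_{x,j}\Bigr)_x\quad(0\le\tau<2T,\ 1\le j\le k),\qquad
V_\tau=\Bigl(\tbinom x\tau\xi^x\sigma_x\Bigr)_x\quad(0\le\tau<T).
\]
Choose $R\le2kT$ of the $U_{\tau,j}$ which form a basis of their span $U$. By Lemma \ref{L.zero}, the $V_\tau$ are linearly independent modulo $U$. So the matrix with these $R+T$ rows has a non-zero minor $\Delta$ of order $R+T\le3kT$.

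The binomial coefficients are integers bounded by $\binom N{2T}\le(9k)^{2T}$. Also $3kT\le(9k)^T$, so $(R+T)!\le(9k)^{T(R+T)}$. Put $\theta_w=9kT^2\log(9k)$ for infinite $w$ and $\theta_w=0$ for finite $w$. Expanding $\Delta$, we find
\begin{equation}\label{E.Delta}
\log|\Delta|_w\le\theta_w+R\log^+\max_x|\ba_x|_w+T\log^+\max_x|\xi^x\sigma_x|_w .
\end{equation}

At $w_0$ we can do better. Let $E(x)=\sum_{j<T}\binom xj(\xi-1)^j$. For $\tau<T$ the polynomial $\binom x\tau E(x)$ has degree less than $2T$. So the vector with entries $\binom x\tau E(x)\,\ba_x\cdot\bz$ lies in $U$, and we may subtract it from $V_\tau$ without changing $\Delta$. The new entries are
\[
\tbinom x\tau\Bigl((\xi^x-E(x))\,\sigma_x+E(x)\,(\sigma_x-\ba_x\cdot\bz)\Bigr).
\]
By the binomial theorem, $|\xi^x-E(x)|_{w_0}\le2^x|\xi-1|_{w_0}^T$ and $|E(x)|_{w_0}\le2^x$. So the large bracket has absolute value at most $2^N\varepsilon$. Hence, for $w=w_0$, the last term of \eqref{E.Delta} may be replaced by $T\log(2^N\varepsilon)$. The product formula for $\Delta$ now gives
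\[
0\le9kT^2\log(9k)+2kTh_2+Th_1+T\mu_{w_0}\log(2^N\varepsilon).
\]
We divide by $T$ and use $\mu_{w_0}N\log2\le2kT\log(9k)$.
\end{proof}

\section{Effectivity for curves with three points at infinity}\label{S.main}

\subsection{The idea in the simplest case}

We begin with an informal outline for $L=K$ and $n=3$. An $S$-integral point $P$ of large height $H$ is very close to $q_1$ at some place $w_0$. For each $m$, Proposition \ref{P.functions} provides the value $\sigma^{(m)}$ at $P$ of a function whose divisor is $em(q_3-q_2)$ up to a bounded number of points. The absolute values of $\sigma^{(m)}$ behave like those of the $m$-th power of an $S$-unit, up to an error $O(H)$ which does not grow with $m$.

Lemma \ref{L.box} gives an $S$-unit $\xi$ of bounded height whose absolute values point in the opposite direction. So for a slowly increasing $m(x)$, the numbers $\xi^x\sigma^{(m(x))}$ have common height $O(H)$. At $w_0$, the factor $\xi^x$ is close to a polynomial in $x$, and $\sigma^{(m)}$ is close to the beginning of its expansion at $q_1$. By Proposition \ref{P.det}, these two facts are incompatible.

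\subsection{Proof of Theorem \ref{T}}

We use Setup \ref{setup}, and we write
\[
s=\#S,\qquad Q=3D_KN_S,\qquad h_0=1+h(X)+h^\Sigma(P).
\]
By Lemma \ref{L.uniform} we may assume that $P$ is smooth, and it is enough to prove $H\le Q^ch_0$.

\medskip

\emph{Choice of parameters.} Put
\[
C=6n+32,\quad r=2ns(C+2)+2,\quad k=er,\quad\kappa=k\log(9k),\quad\eta=dn(C+4)\kappa .
\]
Let $\beta_0=(Q\exp\eta)^{c_2}$, where $c_2$ is admissible in Lemma \ref{L.box} for all degrees up to $d$. Let $M$ be the least integer with $M\ge\max(r,\,10n,\,6n\beta_0+1)$. By \eqref{E.s} we have $\eta\le c\log Q$, and therefore $M\le Q^c$. Let $B_w$ be as in Proposition \ref{P.functions}.

It suffices to derive a contradiction from the assumption $H\ge c_3M^4h_0$, where $c_3=c_3(\delta)$ is large. Since $k\le eM$, this assumption and Lemma \ref{L.uniform} (in particular part (d)) give
\begin{equation}\label{E.large}
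\sum_w\mu_wB_w\le\frac H{2k},\qquad
\sum_w\mu_w\log A_w+\sum_{w\notin\Sigma}\mu_w\lambda_w\le\frac HM,\qquad
H>nM\kappa .
\end{equation}
Put $T=\lceil H/\kappa\rceil$ and $N=6kT$. Then
\begin{equation}\label{E.T}
T>nM,\qquad H\le\kappa T\le2H,\qquad N\le6H .
\end{equation}

\medskip

\emph{Step 1: the points at infinity share the height equally.} Let $H_i=\sum_w\mu_w\lambda_{i,w}$. For $i\neq j$, apply \eqref{E.size} with $m_i=M$, $m_j=-M$ and all other entries $0$. The product formula gives $0\le3H+M(H_i-H_j)$. By symmetry,
\[
|H_i-H_j|\le3H/M .
\]
Partition $\Sigma$ into sets $\Sigma_1,\dots,\Sigma_n$ such that $\lambda_{i,w}=\lambda_w$ for $w\in\Sigma_i$, and put $H_i'=\sum_{w\in\Sigma_i}\mu_w\lambda_w$. By Lemma \ref{L.uniform}(c) and \eqref{E.large},
\[
0\le H_i-H_i'\le H/M,\qquad0\le H-\sum_iH_i'\le H/M .
\]
It follows that $|H_i'-H_j'|\le4H/M$ and $|H_i'-H/n|\le5H/M$. As $M\ge10n$, we get $H_i'\ge H/(2n)$. Define
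\[
\Lambda_{i,w}=\lambda_w/H_i'\quad\text{for }w\in\Sigma_i,\qquad\Lambda_{i,w}=0\quad\text{for all other }w.
\]
The functions $w\mapsto\Lambda_{i,w}$ are non-negative and have disjoint supports, and
\begin{equation}\label{E.Lambda}
\sum_w\mu_w\Lambda_{i,w}=1,\qquad\sum_w\mu_w\Bigl|\lambda_{i,w}-\frac Hn\Lambda_{i,w}\Bigr|=H_i-H_i'+\Bigl|H_i'-\frac Hn\Bigr|\le\frac{6H}M .
\end{equation}

\medskip

\emph{Step 2: choice of the place.} Above each $v\in S$ choose a place $\hat v$ of $L$ of largest weight, and call these $s$ places \emph{distinguished}. By \eqref{E.range}, at most $n-3$ places of $\Sigma$ are not distinguished. In particular fewer than $n$ places lie above $v$, so $\mu_{\hat v}\ge\mu_v/n\ge1/(dn)$. Moreover, some $\Sigma_i$ consists only of distinguished places. We renumber so that this is $\Sigma_1$. Since $H_1'\ge H/(2n)$, we have $s\ge1$, and there is $w_0\in\Sigma_1$ with
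\begin{equation}\label{E.w0}
\mu_{w_0}\ge\frac1{dn},\qquad\mu_{w_0}\lambda_{w_0}\ge\frac H{2ns}.
\end{equation}
In particular $f_1(P)\ne0$. Let $v_0\in S$ be the place below $w_0$.

\medskip

\emph{Step 3: a direction defined over $K$.} The vectors $\nu\in\R^n$ with $\nu_1=0$ and $\sum\nu_i=0$ form a space of dimension $n-2$. For such a vector put $\ell_w=\sum_i\nu_i\Lambda_{i,w}$. For each $w\in\Sigma$ which is not distinguished we impose one linear condition: $\ell_w=\ell_{\hat v}$ if $w$ lies above $v\in S$, and $\ell_w=0$ if $w$ does not lie above $S$. There are at most $n-3$ conditions, so there is a solution with $\sum|\nu_i|=1$.

For this solution, $\ell_w$ depends only on the place of $K$ below $w$, and it vanishes unless that place is in $S$. By Step 1,
\[
\sum_w\mu_w\ell_w=0,\qquad\sum_w\mu_w|\ell_w|=1,\qquad\ell_{w_0}=0 .
\]
The weights of the places above $v$ add up to $\mu_v$. We may therefore apply Lemma \ref{L.box}, over $K$, to $-\ell$ and $v_0$. We obtain $\xi\in K\setminus\{0,1\}$ and $0<\beta\le\beta_0$ with
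\begin{equation}\label{E.xi}
\sum_w\mu_w\bigl|\log|\xi|_w+\beta\ell_w\bigr|\le1,\qquad\log|\xi-1|_{w_0}\le-\eta .
\end{equation}

\medskip

\emph{Step 4: a sequence of small height.} For $0\le x<N$ define $\mm(x)\in\Z^n$ by
\[
m_i(x)=\lfloor x\beta\nu_in/H\rfloor .
\]
Then $m_1(x)=0$ and $\sum_im_i(x)>-n$. By \eqref{E.T} we also have $|m_i(x)|\le6n\beta_0+1\le M$. For each vector $\mm$ which occurs, fix $\sigma$ and $\ba\in L^k$ as in Proposition \ref{P.functions}. Let $(\sigma_x,\ba_x)$ be the pair attached to $\mm(x)$. The vector $\bz$ of that proposition is the same for all $x$. Each $m_i(x)$ is monotonic in $x$ and starts at $0$, so $\mm(x)$ changes at most $nM<T$ times. Thus \eqref{E.jumps} holds.

Since $\Lambda_{i,w}\ge0$, we have $\sum_im_i(x)\frac Hn\Lambda_{i,w}\le x\beta\ell_w$. Hence \eqref{E.size} gives
\[
\log|\xi^x\sigma_x|_w\le B_w+2\lambda_w+M\sum_i\Bigl|\lambda_{i,w}-\frac Hn\Lambda_{i,w}\Bigr|+N\bigl|\log|\xi|_w+\beta\ell_w\bigr| .
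\]
The right-hand side is non-negative and independent of $x$. We sum over $w$ and use \eqref{E.large}, \eqref{E.T}, \eqref{E.Lambda} and \eqref{E.xi}. In the notation of Proposition \ref{P.det}, this gives
\[
h_1\le H+2H+6nH+6H=(6n+9)H .
\]
Moreover $2kh_2\le2k\sum\mu_wB_w\le H$, and $11kT\log(9k)=11\kappa T\le22H$. So Proposition \ref{P.det} yields
\begin{equation}\label{E.upper}
\mu_{w_0}\log(1/\varepsilon)\le(6n+32)H=CH .
\end{equation}

\medskip

\emph{Step 5: the contradiction.} The estimates \eqref{E.approx} apply at $w_0$. By \eqref{E.w0} and the choice of $r$,
\[
\mu_{w_0}\log|\sigma_x-\ba_x\cdot\bz|_{w_0}\le H-(r-2)\frac H{2ns}=-(C+1)H .
\]
By \eqref{E.T}, \eqref{E.w0}, \eqref{E.xi} and the choice of $\eta$,
\[
\mu_{w_0}\log\bigl(|\xi-1|_{w_0}^T|\sigma_x|_{w_0}\bigr)\le-\frac{T\eta}{dn}+3H\le-(C+1)H .
\]
Therefore $\mu_{w_0}\log(1/\varepsilon)\ge(C+1)H$, which contradicts \eqref{E.upper}. We conclude that $H<c_3M^4h_0\le Q^ch_0$.\qed

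\section{Curves with a single point at infinity}\label{S.one}

\begin{proof}[Proof of Theorem \ref{T.one}]
By Lemma \ref{L.uniform} we may assume that $P$ is smooth. Let $q$ be the given point at infinity. Embed $\tilde X$ in its Jacobian $J$ by sending $q$ to $0$, and let $\tilde Y\to\tilde X$ be the pull-back of multiplication by $2$ on $J$. This cover is \'etale of degree $4^g\ge4$. It is geometrically connected, because the fundamental group of $\tilde X$ surjects onto that of $J$.

Let $Y\subset\tilde Y$ be the inverse image of the normalisation of $X$. Embed $Y$ in affine space by the coordinates of $X$ together with further functions, which are necessarily integral over the coordinate ring of $X$. We make this construction at generic points of subvarieties of $\TT_1$ and spread it out, together with the equations of $Y$ and the equations of integral dependence. By \eqref{E.param}, the curve $Y$ has complexity at most $c$ and $h(Y)\le c(1+h(X))$.

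Let $P'\in Y$ lie above $P$. Let $K'$ be the field generated over $K$ by $P'$ and by the points of $J[2]$, and let $S'$ be the set of places of $K'$ above $S$. The equations of integral dependence give
\[
h(P)\le h(P'),\qquad h^{S'}(P')\le c\,\bigl(1+h(X)+h^S(P)\bigr).
\]
The $4^g$ points above $q$ are $K'$-rational points at infinity of $Y$. The degree $[K':K]$ is bounded in terms of $g$, so $N_{S'}\le N_S^c$.

At a prime of good reduction not dividing $2$, the point $P\in J(K)$ extends to a section of an abelian scheme on which multiplication by $2$ is finite and \'etale. So $K'/K$ is unramified at such a prime. Dedekind's bound for the different \cite[Appendix B.2]{BG} then gives $D_{K'}\le(2D_K\mathfrak f)^c$. It remains to apply Theorem \ref{T} to $Y$ and $P'$, with $n=3$, both fields equal to $K'$, and both sets of places equal to $S'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C.all}]
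Let $X$ correspond to $t\in\TT(K)$, in the notation of \S\ref{SS.param}. There is a finitely generated subring of $\OO(\TT)$ over which $\tilde{\mathcal X}$ has a smooth projective model and $Z$ has a finite \'etale model. Call a prime of $K$ bad if one of the generators of this ring takes at $t$ a value which is not integral at that prime. By \eqref{E.param}, the product of the norms of the bad primes is at most $\exp(c(1+h(X)))$.

At all other primes $\tilde X$ has good reduction, and the field $K'$ generated over $K$ by the points at infinity is unramified. Since $[K':K]\le c$, both $D_{K'}$ and the number $\mathfrak f$ attached to $X/K'$ are at most $(3D_K\exp h(X))^c$. We now work over $K'$. We apply Theorem \ref{T.one} if the genus is positive, and Theorem \ref{T} otherwise.
\end{proof}

\section{Comments on the method}\label{S.comments}

\begin{remark}[Comparison with Bilu's criterion]
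If $q_2-q_3$ is torsion, then $X$ has a non-constant unit, and its powers can serve as the functions of Proposition \ref{P.functions}. In general the functions attached to different vectors $\mm$ are not powers of a single one, so they lead to no linear form in logarithms. This does no harm, because Lemma \ref{L.zero} holds for arbitrary non-zero numbers $\sigma_x$. For the same reason the obstruction of \cite{LP} does not affect our argument. Conversely, our results say nothing about the existence of units on covers.
\end{remark}

\begin{remark}[The role of the fields]
Section \ref{S.functions} and Proposition \ref{P.det} use only normalised heights, so they are insensitive to $L$. The arithmetic of a number field enters only in Lemma \ref{L.box}. Condition \eqref{E.range} is what allows us to apply that lemma in $K$ rather than in $L$. For a curve with one point at infinity, the field over which the cover acquires its points varies with the curve. This is the source of the factor $\mathfrak f$ in Theorem \ref{T.one}.
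\end{remark}

\section{Explicit examples}\label{S.examples}

\subsection{The quartic family}
The projective closure of \eqref{E.quartic} meets the line at infinity in a single point, which is smooth. So the curve is geometrically irreducible for all $a,b$. By Corollary \ref{C.all}, there is an effective absolute constant $c$ such that, for all $a,b\in\Z$ for which the genus is positive, the integer solutions satisfy
\[
\log\max(|x|,|y|)\le(|a|+|b|+2)^c .
\]

\subsection{The equation $F=G$}
Let $F$ be a form of degree $m$ without multiple factors, let $K_0$ be its splitting field, and let $\deg G<m$. The projective closure of $F=G$ meets the line at infinity transversally in $m$ points. These points are smooth and $K_0$-rational, whatever $G$ may be.

\begin{proof}[Proof of Corollary \ref{C.FG}]
If $F-G$ is absolutely irreducible, we apply Theorem \ref{T} with $K=L=K_0$, taking for $S=\Sigma$ the set of infinite places.

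In any case $\Psi=F-G$ is irreducible over $\Q$, because its leading form is. If it is not absolutely irreducible, then a rational solution lies on all of its conjugate components, and so it is a singular point. Then $x$ is a root of the resultant of $\Psi$ and $\partial\Psi/\partial y$ with respect to $y$. This resultant is a non-zero integer polynomial with coefficients at most $B^{C}$, so $|x|\le B^C$. The same argument applies to $y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C.tower}]
The extension $K_0\Omega/K_0$ is abelian, and the decomposition group of each finite place is open and computable. Let $K$ be the fixed field of the intersection of the decomposition groups of the places above $S_0$. It is a number field. Let $S$ be the set of its places above $S_0$. Each of them has a unique extension to $K_0\Omega$.

Let $L\subset K_0\Omega$ be generated over $K$ by the coefficients of $G$ and by the solution $P=(x,y)$. Let $\Sigma$ be the set of places of $L$ above $S$. Then $\#\Sigma=\#S$, so Theorem \ref{T} applies.

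It remains to bound $h^\Sigma(P)$, to which only the infinite places contribute. At such a place $w$ the numbers $x,y$ are real. Since $F$ is positive definite, $|P|_w^m\le C|F(x,y)|_w=C|G(x,y)|_w$. As $\deg G<m$, it follows that $|P|_w\le C'\max(1,|G|_w)$, where $|G|_w$ is the largest absolute value of a coefficient and $C'\geq1$ depends only on $F$. Hence $h^\Sigma(P)\le\log C'+h(G)$.
\end{proof}

\subsection{Sharpness}\label{SS.sharp}
For any integer point $P=(x_0,y_0)$ with $F(x_0,y_0)\ne0$, the curve $X$ given by $F(x,y)=F(x_0,y_0)$ contains $P$ and has $h(X)\le m\,h(P)+O(1)$. So no bound of smaller order than $h(X)$ can hold in Theorem \ref{T}.

We finally show that \eqref{E.range} cannot be relaxed. For $n\ge3$, let
\[
X=\PP_1\setminus\{0,1,\dots,n-1\},\qquad f(x)=\frac{x^{n-1}}{(x-1)\cdots(x-n+1)} .
\]
The map $f:X\to\G_m$ is finite. So we can embed $X$ in affine space over $\Q$ by functions which are integral over $\Z[f,1/f]$. Take $K=\Q$ and $S=\{\infty,p\}$, where $p>n$ is a prime. For a positive integer $j$ coprime to $n-1$, let $P_j$ be a point with $f(P_j)=p^j$. Put $L=\Q(P_j)$, and let $\Sigma$ be the set of places of $L$ above $S$.

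The $p$-adic Newton polygon of $x^{n-1}-p^j(x-1)\cdots(x-n+1)$ is a single segment, whose slope has exact denominator $n-1$. So $L$ has degree $n-1$ and only one place above $p$. Therefore
\[
\#\Sigma\le n=\#S+n-2 .
\]
The points $P_j$ are $\Sigma$-integral, and their height tends to infinity with $j$.

\end{document}
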